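\documentclass{amsart}
\usepackage{amssymb}
\usepackage[all]{xy}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\F{\mathbb{F}}
\newcommand\Sph{\mathbb{S}}
\newcommand\one{\mathbf{1}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\proj}{proj}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Shv}{Shv}

\newtheorem{main}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{{\rm(\roman{enumi})}}

\begin{document}

\title[The dimension of topological twin buildings]{On the dimension of
topological twin buildings and compact polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
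We prove that the panels of a strong topological twin building have finite
covering dimension, and that connected panels are homology manifolds with the
homotopy type of a sphere. No group action, Moufang condition or
two-sphericity is assumed. In rank two we obtain that every compact
generalized polygon is finite-dimensional. Hence compact connected generalized
$m$-gons exist only for $m\in\{3,4,6\}$, and every compact connected
projective plane has dimension $2$, $4$, $8$ or $16$. The proof uses Cauty's
fixed point theorem and the nilpotence theorem for $E_\infty$-ring spectra.
\end{abstract}

\maketitle

\section{Introduction}

A basic problem of topological geometry is to determine which spaces can carry
an incidence geometry with continuous operations. For compact projective
planes it has been studied since the 1950s; see \cite{Freudenthal} and the
monograph \cite{CPP}. Two theorems stand out. L\"owen \cite{Loewen} proved
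that a compact connected projective plane of finite covering dimension has
dimension $2$, $4$, $8$ or $16$. Knarr \cite{Knarr} proved a topological
analogue of the Feit--Higman theorem which, in the form given by Kramer
\cite{Polygons}, says that compact connected generalized $m$-gons of finite
covering dimension exist only for $m\in\{3,4,6\}$.

Both theorems assume that the dimension is finite, and it has been a
long-standing open question whether this assumption can fail. It holds in the
presence of a flag-transitive automorphism group \cite{GKK}, by the structure
theory of locally compact groups. A compact polygon, however, need not have
any non-trivial automorphisms.

The same difficulty arises for topological twin buildings, which were
introduced by Kramer \cite{Loop} and developed by Hartnick, K\"ohl and Mars
\cite{HKM}. The results of \cite[Section~5]{HKM} on the topology of connected
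twin buildings assume that the panels are finite-dimensional manifolds. This
is verified there for two-spherical Moufang twin buildings, by means of the
classification of homogeneous polygons; the case of twin trees is left open.

In this article we show that finiteness of the dimension follows from the
axioms.

\begin{main}\label{MainTwin}
Let $\Delta$ be a strong topological twin building of irreducible type $(W,S)$
with $|S|\geq 2$. Then one of the following holds:
\begin{enumerate}
\item All panels are totally disconnected.
\item Every panel has some finite covering dimension $n\geq 1$, is a Euclidean
neighbourhood retract and a homology $n$-manifold, and is homotopy equivalent
to $S^n$. Moreover, $m_{rs}\in\{2,3,4,6,\infty\}$ for all distinct $r,s\in S$.
\end{enumerate}
\end{main}

The proof applies equally to compact polygons and makes the theorems of
L\"owen and Knarr unconditional. Generalized $m$-gons are always thick, with
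$m\geq3$.

\begin{main}\label{MainPolygon}
The point space of a compact generalized $m$-gon has finite covering
dimension. If it is connected, then $m\in\{3,4,6\}$. The point space of a
compact projective plane has dimension $0$, $2$, $4$, $8$ or $16$.
\end{main}

Panels of dimension $1$ or $2$ are homeomorphic to spheres, since homology
manifolds of these dimensions are manifolds. We do not decide whether panels
of higher dimension are manifolds.

It is classical that a punctured line of a compact connected plane can be
shrunk to a point through homeomorphisms. We let the centre of this
contraction vary and call the resulting structure a \textbf{dilation space}
(Definition~\ref{DefDilation}). The core of the article is the following
result, in which $K^+$ denotes the one-point compactification.

\begin{main}\label{MainDilation}
For a dilation space $K$ the following are equivalent:
\begin{enumerate}
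\item $K$ has finite covering dimension.
\item $K$ has finite cohomological dimension over $\Z$ or over some field.
\item $\widetilde H_*(K^+;\Z)\neq0$.
\end{enumerate}
If they hold and $n=\dim K$, then $K$ is a homology $n$-manifold, and $K^+$ is
a Euclidean neighbourhood retract which is homotopy equivalent to $S^n$.
\end{main}

The main point is that (iii) implies (i). An elementary argument shows that
$K^+$ has the homology of a sphere. Homology alone cannot bound the dimension,
since Dranishnikov \cite{Dranishnikov} has constructed infinite-dimensional
compacta of finite integral cohomological dimension. What is needed is an
actual map of degree one from a suspension of $K^+$ to a sphere. We obtain it
from May's nilpotence conjecture, proved by Mathew, Naumann and Noel
\cite{MNN}. The idea of applying their theorem to the unit of a Verdier
quotient, in order to pass from a transfer to a finiteness statement, is taken
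from the work of Clausen, Mathew, Naumann and Noel on algebraic $K$-theory
\cite{CMNN}.

To verify (iii) for punctured panels we use Cauty's Lefschetz theorem for
locally equiconnected spaces \cite{Cauty05}, \cite{Cauty17}. Its published
proof is long, and we have not rechecked it. It enters only in
Proposition~\ref{NotAcyclic}, and Remark~\ref{WithoutCauty} records what is
proved without it.

\medskip

The article is organized as follows. In Section~\ref{SecTwin} we construct
dilations on the punctured panels of a twin building.
Section~\ref{SecHomology} computes the homology of a dilation space, and
Section~\ref{SecDimension} proves Theorem~\ref{MainDilation}. In
Section~\ref{SecPanels} we return to buildings and deduce
Theorems~\ref{MainTwin} and~\ref{MainPolygon}.

\section{Twin buildings and dilations}\label{SecTwin}

\subsection{Continuity of co-projections}

Let $\Delta=(\Delta_+,\Delta_-,\delta^*)$ be a thick twin building of type
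$(W,S)$, where $S$ is finite. We write $P_t(c)$ for the $t$-panel of a chamber
$c$. If $P$ is a $t$-panel and $z$ is a chamber in the other half, then the
\textbf{co-projection} $\proj_P(z)$ is the unique $p\in P$ such that
$\delta^*(p,z)$ has a reduced expression beginning with $t$. We use the
following standard facts; see \cite[Section~5.8]{AB} and
\cite[Section~2.1]{HKM}.

\begin{itemize}
\item[(F1)] If $\delta^*(x,q)=w$, then $\delta^*(x,q')\in\{w,wt\}$ for
$q'\in P_t(q)$, and $\delta^*(x',q)\in\{w,tw\}$ for $x'\in P_t(x)$.
\item[(F2)] The co-projections between opposite panels $P$ and $Q$ are
mutually inverse bijections. A chamber $x\in P$ is opposite every chamber of
$Q$ except $\proj_Q(x)$.
\item[(F3)] Let $r,s\in S$ be distinct. If $x,x'$ lie in one $r$-panel and are
both opposite $q$, then $\proj_{P_s(q)}(x)=\proj_{P_s(q)}(x')$.
\item[(F4)] Any two chambers of one half have a common opposite chamber.
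\end{itemize}

\begin{defin}
A thick twin building with a topology on each half is \textbf{admissible} if
the following hold:
\begin{itemize}
\item[(A1)] All panels are compact Hausdorff spaces.
\item[(A2)] For each $t\in S$ the map $(q,z)\mapsto\proj_{P_t(q)}(z)$ is
continuous on the set of pairs with $\delta^*(q,z)\in\{1,t\}$.
\end{itemize}
\end{defin}

By (F2) and (F4), panels of the same type in an admissible twin building are
homeomorphic.

\begin{ex}\label{Examples}
(a) Strong topological twin buildings in the sense of \cite[Section~3.5]{HKM}
are admissible. Property (A1) is established in \cite[Section~3.2]{HKM}, and
(A2) follows from the lemma in \cite[Section~3.6]{HKM}.

(b) A compact generalized $m$-gon has compact Hausdorff point and line spaces,
and the chain joining two vertices at distance $m-1$ depends continuously on
its ends. Its point rows and line pencils are compact
\cite[Chapter~2]{Polygons}. Twin the flag space with a copy of itself in the
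usual way. Co-projections then become ordinary projections, and (A2) is the
continuity axiom just stated. So this twin building is admissible.
\end{ex}

\subsection{Dilations of punctured panels}

For the rest of this section $\Delta$ is admissible. The following lemma is a
version with variable centre of the multiplication constructed in
\cite[Proposition~1.1]{GKK} and \cite[Section~3.6]{HKM}.

\begin{lem}\label{Dilations}
Let $r,s\in S$ with $3\leq m_{rs}\leq\infty$, and let $c,d,e$ be distinct
chambers of an $s$-panel. Put $K:=P_r(c)\setminus\{c\}$ and
$T:=P_s(c)\setminus\{d\}$. Then there is a continuous map
\[
T\times K\times K\to K,\qquad (a,x,v)\mapsto\lambda^x_a(v),
\]
such that $\lambda^x_e(v)=v$ and $\lambda^x_c(v)=\lambda^x_a(x)=x$, and such
that $(a,x,v)\mapsto(a,x,\lambda^x_a(v))$ is a homeomorphism of
$(T\setminus\{c\})\times K\times K$.
\end{lem}

\begin{proof}
Put $P:=P_r(c)$, $P':=P_r(d)$ and $K':=P'\setminus\{d\}$. Choose a chamber $b$
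with $\delta^*(d,b)=s$. It is opposite $c$. For $x\in K$ let
$q_x:=\proj_{P_r(b)}(x)$. Then $\delta^*(x,q_x)=r$, the chamber $q_x$ is
opposite $c$, and (F3) gives $\proj_{P_s(c)}(q_x)=\proj_{P_s(c)}(b)=d$.

For $a\in T$ let
\[
y=y(a,x):=\proj_{P_s(q_x)}(a).
\]
By (F2) this chamber is opposite $d$. It is opposite $c$ if $a\neq c$, whereas
$\delta^*(c,y)=s$ if $a=c$. For $z\in P'$ define
\[
g:=\proj_{P_r(y)}(z),\qquad \mu^x_a(z):=\proj_P(g).
\]
By (A2) the chamber $g$ depends continuously on $(a,x,z)$. We establish four
properties of $\mu$.

(1) If $a\neq c$, then $P_r(y)$ is opposite both $P$ and $P'$. Hence
$\mu^x_a\colon P'\to P$ is bijective, and it maps $d$ to $c$ by (F3). Its
inverse $\proj_{P'}\circ\proj_{P_r(y)}$ is jointly continuous in $a$, $x$ and
its argument.

(2) The map $\mu$ is continuous on $T\times K\times K'$, with values in $K$.
Indeed, for $z\in K'$ the chamber $g$ is opposite $d$. Hence
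$h:=\proj_{P_s(g)}(d)$ is opposite $c$, and $p:=\proj_P(h)\in K$ depends
continuously on $(a,x,z)$. Since $\delta^*(p,h)=r$, we have
$\delta^*(p,g)\in\{r,rs\}$. Therefore $p=\proj_P(g)=\mu^x_a(z)$.

(3) The map $\mu^x_c$ is constant with value $x$. Indeed, for $a=c$ two
applications of (F1) give $\delta^*(x,y)\in\{r,rs\}\cap\{s,rs\}$. Hence
$\delta^*(x,y)=rs$ and $\delta^*(x,g)\in\{rs,rsr\}$. Both words are reduced,
as $m_{rs}\geq3$, and so $\proj_P(g)=x$.

(4) By (F3) the chamber $z_x:=\proj_{P'}(y(a,x))\in K'$ is independent of
$a\in T$. For $z=z_x$ we have $g=y$, and $\delta^*(x,y)\in\{r,rs\}$. Hence
$\mu^x_a(z_x)=x$ for all $a\in T$.

It follows that $\lambda^x_a:=\mu^x_a\circ(\mu^x_e)^{-1}$ has the required
properties.
\end{proof}

\subsection{Connected and totally disconnected panels}

For polygons the results of this subsection are known; compare
\cite[Chapter~2]{Polygons}.

\begin{lem}\label{Peano}
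Suppose that $m_{rs}\geq3$ and that the $s$-panels are not totally
disconnected. Then the $r$-panels are metrizable, locally connected and
without isolated points.
\end{lem}

\begin{proof}
Choose a non-degenerate continuum in an $s$-panel, a countably infinite subset
of this continuum, and an accumulation point $c$ of that subset. By the
boundary bumping theorem, $c$ lies in arbitrarily small non-degenerate
continua $J\subset P_s(c)$. We use the notation of Lemma~\ref{Dilations}. Let
$\{a_k\}\subset T\setminus\{c\}$ be a countable set which accumulates at $c$.
Note that for compact $C\subset K$ the sets $\lambda^x_a(C)$ shrink to $x$ as
$a\to c$.

Let $Y\subset K$ be compact, and let $O\supset Y$ be open and relatively
compact in $K$. The sets $\{(x,\lambda^x_{a_k}(v))\mid x\in K,\ v\in O\}$ are
open in $K\times K$. Their intersection meets $Y\times Y$ precisely in the
diagonal. A compact Hausdorff space with a $G_\delta$ diagonal is metrizable
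by \v{S}ne\u{\i}der's theorem. Hence $K$ is locally metrizable.

Let $C$ be a compact neighbourhood of $x\in K$. For $J\subset T$ as above, the
set $\bigcup_{a\in J}\lambda^x_a(C)$ is a connected neighbourhood of $x$, and
it is small if $J$ is small. Hence $K$ is locally connected. For $v\neq x$ the
set $\{\lambda^x_a(v)\mid a\in J\}$ is a non-degenerate continuum through $x$,
so $x$ is not isolated.

Finally, let $c'\in K$, and let $q$ be opposite both $c$ and $c'$. By (F3) the
homeomorphism $\proj_{P_s(c')}\circ\proj_{P_s(q)}\colon P_s(c)\to P_s(c')$
maps $c$ to $c'$. So the preceding arguments also apply to
$P_r(c)\setminus\{c'\}$. The two punctured panels cover the compact space
$P_r(c)$, and the lemma follows.
\end{proof}

\begin{defin}\label{DefDilation}
A \textbf{dilation space} is a second countable locally compact Hausdorff
space $K$ with more than one point, together with a continuous map
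\[
[0,1]\times K\times K\to K,\qquad (t,x,y)\mapsto\lambda^x_t(y),
\]
subject to the following axioms:
\begin{itemize}
\item[(D1)] $\lambda^x_1(y)=y$ and $\lambda^x_0(y)=\lambda^x_t(x)=x$.
\item[(D2)] The map $(t,x,y)\mapsto(t,x,\lambda^x_t(y))$ is a homeomorphism of
$(0,1]\times K\times K$.
\end{itemize}
\end{defin}

The model is $\R^n$ with $\lambda^x_t(y)=x+t(y-x)$. The product of two
dilation spaces is a dilation space.

\begin{prop}\label{Dichotomy}
Let $\Delta$ be admissible, of irreducible type and of rank at least two. Then
either all panels are totally disconnected, or every panel $P$ is metrizable
and $P\setminus\{c\}$ is a dilation space for every $c\in P$.
\end{prop}

\begin{proof}
Suppose that some panel is not totally disconnected. A non-empty locally
connected space without isolated points is not totally disconnected either.
Since the diagram is connected, the conclusion of Lemma~\ref{Peano} therefore
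holds for all panels. By the Mazurkiewicz--Moore theorem they are locally
arcwise connected.

Given $P=P_r(c)$, choose $s$ with $m_{rs}\geq3$, a chamber
$d\in P_s(c)\setminus\{c\}$, and an arc
$\gamma\colon[0,1]\to P_s(c)\setminus\{d\}$ with $\gamma(0)=c$. Apply
Lemma~\ref{Dilations} with $e=\gamma(1)$ and substitute $a=\gamma(t)$.
\end{proof}

\section{The homology of dilation spaces}\label{SecHomology}

Throughout this section $K$ is a dilation space, $K^+=K\cup\{\infty\}$, and
$D$ denotes the diagonal of $K$, which is closed in $K\times K^+$. We use
singular homology and cohomology. On locally contractible metrizable spaces
the latter agrees with sheaf cohomology \cite[III.1]{Bredon}.

\subsection{Expansions}

For $t>0$ let $\eps^x_t$ be the inverse of $\lambda^x_t$, extended to $K^+$ by
$\eps^x_t(\infty):=\infty$. The map $(t,x,y)\mapsto\eps^x_t(y)$ is continuous
on $(0,1]\times K\times K^+$. For $y\neq x$ we put $\eps^x_0(y):=\infty$.

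\begin{lem}\label{Expansion}
\begin{enumerate}
\item For every $Y\subset K$ the set $Y\times\{\infty\}$ is a strong
deformation retract of $(Y\times K^+)\setminus D$. In particular,
$K^+\setminus\{x\}$ is contractible for $x\in K$, and
$H_*(K,K\setminus\{x\})\cong\widetilde H_*(K^+)$.
\item Let $C\subset K$ be compact, let $x\in C$, and put
$C':=\bigcup_{t\in[0,1]}\lambda^x_t(C)$. Then the inclusion
$K^+\setminus C'\to K^+\setminus C$ is null-homotopic relative to $\infty$.
\item The space $K$ is contractible, and $K^+$ is connected and locally
contractible. Each group $H_k(K^+;\Z)$ is finitely generated.
\end{enumerate}
\end{lem}

\begin{proof}
We claim that $\eps$ is continuous on
$[0,1]\times((K\times K^+)\setminus D)$. Let $y_0\neq x_0$, choose disjoint
neighbourhoods $O$ of $x_0$ and $O'$ of $y_0$, and let $C\subset K$ be
compact. For $(t,x)$ near $(0,x_0)$ we have $\lambda^x_t(C)\subset O$, and
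hence $\eps^x_t(O')\cap C=\emptyset$. This proves the claim. As
$\eps^x_t(y)\neq x$ for $y\neq x$, we obtain (i). If $y\notin C'$, then
$\eps^x_t(y)\notin C$ for all $t$, which gives (ii).

The homotopy $\lambda^x_t$ contracts $K$ and fixes $x$. So $K$ is locally
contractible at $x$, and (ii) gives local contractibility at $\infty$. The
paths $t\mapsto\eps^x_t(y)$ show that $K^+$ is connected. A compact locally
contractible space has finitely generated integral cohomology in each degree
\cite[II.17]{Bredon}. The same then holds for its homology
\cite[Proposition~3F.12]{Hatcher}.
\end{proof}

\subsection{Local homology}

\begin{prop}\label{RankOne}
Either $\widetilde H_*(K^+;\Z)=0$, or $K^+$ has the integral homology of $S^n$
for some $n\geq1$.
\end{prop}

\begin{proof}
Fix $o\in K$ and a field $\F$. By Lemma~\ref{Expansion} and the universal
coefficient theorem it suffices to show that $H:=H^*(K,K\setminus\{o\};\F)$
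has total dimension at most one.

Let $\alpha,\beta\in H$ be homogeneous and non-zero. By
Lemma~\ref{Expansion}(i) and the contractibility of $K$, the restriction
\[
H^*(K\times K^+,(K\times K^+)\setminus D)\to H^*(K^+,K^+\setminus\{o\})
\]
to $\{o\}\times K^+$ is an isomorphism. Hence there is a class
$\theta\in H^*(K^2,K^2\setminus D)$ which restricts to $\beta$ on
$\{o\}\times K$. Let $\beta'\in H$ be its restriction to $K\times\{o\}$.

Consider the three homotopies $K^2\to K\times K^2$ which send $(x,y)$ to
\[
(x;\,\lambda^o_t(x),\,y),\qquad
(\lambda^x_t(y);\,x,\,y),\qquad
(y;\,x,\,\lambda^o_{1-t}(y)).
\]
At every time the preimage of $\{o\}\times D$ is $\{(o,o)\}$. Together they
join $(x;o,y)$ to $(y;x,o)$. Pulling back $\alpha\times\theta$ we find
\[
\alpha\times\beta=\pm\,\beta'\times\alpha
\quad\text{in }H^*(K^2,K^2\setminus\{(o,o)\};\F).
\]
The cross product is injective on $H\otimes H$. Hence $\beta$ is a multiple of
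$\alpha$.
\end{proof}

Let $\Lambda$ be $\Z$ or a field. The cohomological dimension $\dim_\Lambda K$
is the supremum of all $k$ such that $H^k_c(V;\Lambda)\neq0$ for some open
$V\subset K$.

\begin{lem}\label{TopDegree}
If $k=\dim_\Lambda K$ is finite, then $\widetilde H^k(K^+;\Lambda)\neq0$.
\end{lem}

\begin{proof}
Assume the contrary, and let $V\subset K$ be open. Every $x\in V$ has an open
neighbourhood $B$ with compact closure $C$ such that $C'\subset V$, in the
notation of Lemma~\ref{Expansion}(ii). The map $H^k_c(B)\to H^k_c(V)$ factors
through
\[
H^k(K^+,K^+\setminus C)\to H^k(K^+,K^+\setminus C').
\]
By assumption every class on the left is the coboundary of a class in
$H^{k-1}(K^+\setminus C,\infty)$. So this map is zero by
Lemma~\ref{Expansion}(ii). Since $H_c^{k+1}$ vanishes on all open sets, the
Mayer--Vietoris sequence shows that the images of the groups $H^k_c(B)$
generate $H^k_c(V)$. Thus $H^k_c(V)=0$ for all $V$, a contradiction.
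\end{proof}

\section{The dimension of dilation spaces}\label{SecDimension}

\subsection{Sheaves of spectra}

For a locally compact metrizable space $X$ let $\Shv(X)$ be the stable
symmetric monoidal $\infty$-category of sheaves of spectra on $X$. These
sheaves are not assumed to be hypercomplete. The unit is the constant sheaf
$\Sph_X$ on the sphere spectrum $\Sph$, and $\Hom$ denotes mapping spectra.

For a spectrum $E$ we write $\Gamma(X;E)$ and $\Gamma_c(X;E)$ for the sections
and the compactly supported sections of the constant sheaf. If $X'\subset X$
is open or closed, then $\Gamma(X,X';E)$ is the fibre of
$\Gamma(X;E)\to\Gamma(X';E)$. We omit $E$ if $E=\Sph$. The following facts can
be found in \cite[Sections~7.1 and~7.3]{HTT} and \cite{Volpe}.

\begin{itemize}
\item[(S1)] Direct images under proper maps satisfy base change and the
projection formula.
\item[(S2)] The functor $\Gamma_c$ preserves colimits. In particular,
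$\Gamma_c(X)\otimes E\simeq\Gamma_c(X;E)$.
\item[(S3)] The group $\pi_{-j}\Gamma(X;E)$ is the group of homotopy classes
of maps from $X$ to a CW model of $\Omega^\infty\Sigma^jE$. In particular,
$\Gamma(-;E)$ is homotopy invariant, and
\[
\pi_{-j}\Gamma_c(X)=\pi_{-j}\Gamma(X^+,\infty)
=\varinjlim_N\,[\Sigma^NX^+,S^{N+j}].
\]
\end{itemize}

By (S3) and the classical vanishing of cohomotopy above the dimension,
$\Gamma_c(X)$ is bounded below if $X$ is a locally closed subset of a
Euclidean space. We also need the following theorem, which applies in
particular to $E_\infty$-rings and has no connectivity hypothesis.

\begin{thm}[Mathew--Naumann--Noel \cite{MNN}]\label{May}
Let $\mathcal Q$ be an $H_\infty$-ring spectrum. Then every element of the
kernel of the Hurewicz homomorphism $\pi_*\mathcal Q\to H_*(\mathcal Q;\Z)$ is
nilpotent.
\end{thm}

\subsection{A map of degree one}

\begin{prop}\label{DegreeOne}
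Let $K$ be a dilation space, and let $\sigma\colon S^n\to K^+$ be a pointed
map which is an isomorphism in integral homology. Then for some $N$ there is a
pointed map $f\colon\Sigma^NK^+\to S^{n+N}$ such that $f\circ\Sigma^N\sigma$
has degree one.
\end{prop}

\begin{proof}
Put $R:=\Gamma_c(K)=\Gamma(K^+,\infty)$. By (S3) it suffices to show that
\[
\sigma^*\colon R\to\Sigma^{-n}\Sph
\]
is an equivalence. By (S2) the map $\sigma^*\otimes H\Z$ is the map induced by
$\sigma$ in reduced integral cohomology, hence an equivalence. By the Hurewicz
theorem it remains to prove that $R$ is bounded below.

\medskip\noindent\textsc{Step 1:} \textit{A transfer.}
Write $S^n=\R^n\cup\{\infty\}$. The set $M:=\sigma^{-1}(K)$ is open in $\R^n$,
and the restriction $g\colon M\to K$ of $\sigma$ is proper. Put
$\one:=\Sph_K$ and $A:=g_*\Sph_M$, and let $\eta\colon\one\to A$ be the unit.
Since $K$ is contractible, $\Hom(\one,\one)\simeq\Sph$. We claim that
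$\sigma^*$ factors as
\begin{equation}\label{Transfer}
R\longrightarrow\Hom(A,\Sigma^{-n}\one)
\overset{\eta^*}{\longrightarrow}
\Hom(\one,\Sigma^{-n}\one)\simeq\Sigma^{-n}\Sph.
\end{equation}

Let $\pi\colon K\times S^n\to K$ be the projection, and let $\mathcal E$ be
the extension by zero of $\Sph_{K\times\R^n}$ to $K\times S^n$. Then
$\pi_*\mathcal E\simeq\Sigma^{-n}\one$ by (S1). The preimage $G$ of $D$ under
$\mathrm{id}\times\sigma$ is the image of the closed embedding
\[
i\colon M\to K\times S^n,\qquad u\mapsto(g(u),u).
\]
It is contained in $K\times\R^n$. Hence
$\Gamma(K\times S^n,(K\times S^n)\setminus G)\simeq\Hom(i_*\Sph_M,\mathcal E)$.
As $\pi i=g$, the functor $\pi_*$ maps this spectrum to
$\Hom(A,\Sigma^{-n}\one)$. By adjunction, the composite of this map with
$\eta^*$ is the map which forgets supports. We obtain a commutative diagram
\[
\xymatrix@C=1.1em{
\Gamma(K\times K^+,(K\times K^+)\setminus D)\ar[r]\ar[d]_{\simeq}&
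\Gamma(K\times S^n,(K\times S^n)\setminus G)\ar[r]\ar[d]&
\Hom(A,\Sigma^{-n}\one)\ar[d]^{\eta^*}\\
\Gamma(K\times K^+,K\times\{\infty\})\ar[r]&
\Gamma(K\times S^n,K\times\{\infty\})\ar[r]^-{\simeq}&
\Hom(\one,\Sigma^{-n}\one).
}
\]
The left vertical map is an equivalence by Lemma~\ref{Expansion}(i). Since $K$
is contractible, the bottom row is $\sigma^*$. This proves \eqref{Transfer}.

\medskip\noindent\textsc{Step 2:} \textit{Nilpotence.}
Let $\mathcal C$ be the thick subcategory of $\Shv(K)$ generated by the
objects $A^{\otimes k}$ with $k\geq0$, and let $\mathcal I$ be the thick
subcategory generated by those with $k\geq1$. Then $\mathcal C$ is essentially
small and symmetric monoidal, and $\mathcal I$ is a tensor ideal in
$\mathcal C$. By \cite[Theorem~I.3.6]{NS} the Verdier quotient
$\mathcal C/\mathcal I$ and the quotient functor are symmetric monoidal. Thus
\[
\mathcal Q:=\Hom_{\mathcal C/\mathcal I}(\one,\one)
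\]
is an $E_\infty$-ring, whose unit is the map
$\Sph\simeq\Hom_{\mathcal C}(\one,\one)\to\mathcal Q$.

The object $A$ vanishes in the quotient. By \eqref{Transfer} the composite
\[
\Sigma^nR\overset{\sigma^*}{\longrightarrow}\Sph\longrightarrow\mathcal Q
\]
is therefore null. Its first arrow becomes an equivalence after tensoring with
$H\Z$. Hence the Hurewicz image of $1\in\pi_0\mathcal Q$ is zero. By
Theorem~\ref{May} the element $1$ is nilpotent, and so $\mathcal Q=0$. This
means that $\one$ vanishes in $\mathcal C/\mathcal I$. As $\mathcal I$ is
thick, we conclude that $\one\in\mathcal I$.

\medskip\noindent\textsc{Step 3:} \textit{Boundedness.}
The sheaves $\mathcal F$ for which $\Gamma_c(K;\mathcal F)$ is bounded below
form a thick subcategory of $\Shv(K)$. For $k\geq1$, (S1) gives
\[
\Gamma_c(K;A^{\otimes k})\simeq\Gamma_c(M\times_K\dots\times_KM).
\]
The $k$-fold fibre product is locally closed in $\R^{nk}$, so this spectrum is
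bounded below. The subcategory therefore contains $\mathcal I$, and by Step~2
it contains $\one$. Thus $R$ is bounded below.
\end{proof}

\subsection{Essential maps}

The dilations allow us to concentrate a map of degree one in an arbitrarily
small neighbourhood of a varying point. This bounds the dimension.

\begin{prop}\label{Bound}
Let $K$ be a dilation space and $m\geq1$. Suppose that there are pointed maps
$\sigma\colon S^m\to K^+$ and $f\colon K^+\to S^m$ such that $f\sigma$ has
degree one. Then $\dim K\leq2m+1$.
\end{prop}

\begin{proof}
By the countable sum theorem it suffices to bound the dimension of a compact
set $Y\subset K$. Let $I:=[-1,1]^{m+1}$, and let $\|\cdot\|$ be the maximum
norm. Consider a map $(\varphi,\psi)\colon Y\to I\times I$, and put
$Y_1:=\varphi^{-1}(\partial I)$ and $Y_2:=\psi^{-1}(\partial I)$. By
Alexandroff's characterization of dimension through essential maps
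\cite{Engelking}, we have to show that the restriction of $(\varphi,\psi)$ to
$Y_1\cup Y_2$ extends to a map $Y\to\R^{2m+2}\setminus\{0\}$.

Write the points of $I$ as $(u,s)$ with $u\in[-1,1]^m$ and $s\in[-1,1]$.
Regard $\sigma$ as a map on $[-1,1]^m$ which sends the boundary to $\infty$.
Regard the target of $f$ as the Euclidean unit sphere in $\R^{m+1}$, with base
point $p$. For $t\in(0,1]$ define
\[
E_t\colon Y\times I\to\R^{m+1},\qquad
E_t(y,u,s):=\tfrac{1-s}{2}\,f\bigl(\eps^y_t(\sigma(u))\bigr)+\tfrac{1+s}{2}\,p.
\]
On $Y\times\partial I$ this map takes values in the unit sphere, and it equals
$p$ outside the face $s=-1$. The map $E_1$ does not depend on $y$ and has
degree $\pm1$ on $\partial I$. After composing $\sigma$ with a reflection we
may assume that this degree is $1$. Then, for every $t$,
\begin{equation}\label{Boundary}
E_t|_{Y\times\partial I}\text{ is homotopic in }\R^{m+1}\setminus\{0\}
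\text{ to the projection onto }\partial I.
\end{equation}

The set $C:=f^{-1}(-p)$ is a compact subset of $K$. If $E_t(y,u,s)=0$, then
$\sigma(u)\in\lambda^y_t(C)$. Extend $\varphi$ to a map
$\bar\varphi\colon K^+\to\R^{m+1}$. By (D1) and compactness we can fix $t>0$
such that $\|\bar\varphi(z)-\varphi(y)\|<\frac12$ for all $y\in Y$ and
$z\in\lambda^y_t(C)$. By general position there is a map
$\chi\colon[-1,1]^m\to\R^{m+1}\setminus\{0\}$ with
$\|\chi-\bar\varphi\sigma\|<\frac12$. It follows that
\begin{equation}\label{Close}
E_t(y,u,s)=0\quad\Longrightarrow\quad\|\chi(u)-\varphi(y)\|<1.
\end{equation}

Write $\psi(y)=(u(y),s(y))$, and put
\[
\varphi'(y):=\chi(u(y)),\qquad \psi'(y):=E_t(y,\psi(y)).
\]
The map $(\varphi',\psi')$ has no zero on $Y$. We claim that on $Y_1\cup Y_2$
it is homotopic to $(\varphi,\psi)$ through maps without zeros. Borsuk's
homotopy extension theorem then finishes the proof.

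First move $\varphi'$ linearly to $\varphi$, keeping $\psi'$ fixed. No zero
occurs on $Y_2$, because $\psi'\neq0$ there. If $y\in Y_1$ and $\psi'(y)=0$,
then $\|\varphi(y)\|=1$, and by \eqref{Close} the segment from $\varphi'(y)$
to $\varphi(y)$ misses $0$.

Next, \eqref{Boundary} provides a homotopy without zeros from $\psi'|_{Y_2}$
to $\psi|_{Y_2}$. By Tietze's theorem it extends to an $\R^{m+1}$-valued
homotopy from $\psi'$ to $\psi$ on $Y_1\cup Y_2$. Since $\varphi\neq0$ on
$Y_1$, this joins $(\varphi,\psi')$ to $(\varphi,\psi)$ without zeros.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MainDilation}]
It is standard that (i) implies (ii), and (ii) implies (iii) by
Lemma~\ref{TopDegree}.

Assume (iii). By Proposition~\ref{RankOne} the space $K^+$ has the homology of
$S^n$ for some $n\geq1$. Put $K_1:=K\times\R$, so that $K_1^+=\Sigma K^+$ has
the homology of $S^{n+1}$. For $x\in K_1$ the contractible open sets $K_1$ and
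$K_1^+\setminus\{x\}$ cover $K_1^+$ and have path-connected intersection.
Hence $K_1^+$ is simply connected, and the Hurewicz theorem yields a pointed
homology isomorphism $S^{n+1}\to K_1^+$. Since
$\Sigma^NK_1^+=(K_1\times\R^N)^+$, Propositions~\ref{DegreeOne}
and~\ref{Bound} show that the dilation space $K_1\times\R^N$ is
finite-dimensional for some $N$. This proves (i).

The compact metrizable space $K^+$ is now finite-dimensional and locally
contractible, hence a Euclidean neighbourhood retract
\cite[Theorem~A.7]{Hatcher}. By Lemma~\ref{Expansion}(i) the space $K$ is a
homology $n$-manifold. Alexandroff's theorem gives $\dim K=\dim_\Z K$, and
this equals $n$ by Lemma~\ref{TopDegree}.

Finally, the cover by $K$ and $K^+\setminus\{x\}$ shows that $K^+$ is homotopy
equivalent to the suspension of $K\setminus\{x\}$, a space with the homology
of $S^{n-1}$. For $n\geq2$ this suspension is simply connected, and hence
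equivalent to $S^n$. For $n=1$ the space $K\setminus\{x\}$ has two acyclic
components, so its suspension is equivalent to $S^1$.
\end{proof}

\section{The topology of connected panels}\label{SecPanels}

\subsection{Panels are not acyclic}

A space $X$ is \textbf{locally equiconnected} if, on some neighbourhood of the
diagonal in $X\times X$, the two projections are homotopic relative to the
diagonal. This property passes to finite products and to open subsets.

\begin{thm}[Cauty \cite{Cauty05}; see also \cite{Cauty10},
\cite{Cauty17}]\label{Cauty}
Let $X$ be a metrizable locally equiconnected space, and let $F\colon X\to X$
be a continuous map whose image lies in a compact subset of $X$. Then the
Lefschetz number of $F$ in rational singular homology is defined, and $F$ has
a fixed point if this number is non-zero.
\end{thm}

We only need the case in which $X$ has the rational homology of a point.

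\begin{prop}\label{NotAcyclic}
Let $(P,\rho)$ be a compact metric space with distinct points
$\infty_1,\infty_2$ such that $K_i:=P\setminus\{\infty_i\}$ is a dilation
space for $i=1,2$. Then $\widetilde H_*(P;\Q)\neq0$.
\end{prop}

\begin{proof}
We first glue the two families of dilations. Denote them by $\lambda^x_{i,t}$.
For $t>0$ we regard them as homeomorphisms of $P=K_i^+$. Choose continuous
functions $\kappa_1,\kappa_2\colon P\to[0,1]$ such that $\kappa_i=1$ near
$\infty_i$ and $\kappa_1\kappa_2=0$. Put
\[
L^x_{i,t}:=\lambda^x_{i,\max(t,\kappa_i(x))},\qquad
L^x_t:=L^x_{2,t}\circ L^x_{1,t},
\]
where $L^x_{i,t}:=\mathrm{id}$ for $x=\infty_i$. For $t>0$ the map $L^x_t$ is
a homeomorphism of $P$ which fixes $x$. Both $L^x_t(y)$ and $(L^x_t)^{-1}(y)$
are continuous in $(t,x,y)$, and $L^x_1=\mathrm{id}$.

The set $\{\kappa_i<1\}$ has positive distance from $\infty_i$. Hence
$L^x_{i,t}(y)$ is defined and continuous for all $t\in[0,1]$ when $\rho(x,y)$
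is small enough. Since $L^x_{1,t}(x)=x$, there is $\delta>0$ such that
$L^x_t(y)$ is defined and continuous for $t\in[0,1]$ and
$\rho(x,y)\leq\delta$. There we have $L^x_0(y)=x$, because $\kappa_1(x)=0$ or
$\kappa_2(x)=0$. Thus $P$ is locally equiconnected, and so is
\[
X:=\{(x,y)\in P\times P\mid x\neq y\}.
\]

By Lemma~\ref{Expansion}(i) the first projection $X\to P$ is a homotopy
equivalence over each of $K_1$, $K_2$ and $K_1\cap K_2$. By the
Mayer--Vietoris sequence it is an isomorphism in homology.

By uniform continuity there is a continuous function
$\tau\colon(0,\infty)\to(0,1]$ such that $\rho(x,L^x_{\tau(a)}(z))<a$ whenever
$\rho(x,z)\leq\delta$. For $(x,y)\in X$ the point
\[
y':=\bigl(L^x_{\tau(\rho(x,y))}\bigr)^{-1}(y)
\]
therefore satisfies $\rho(x,y')>\delta$. The continuous map
\[
F\colon X\to X,\qquad F(x,y):=(y',x),
\]
takes values in the compact set $\{\rho\geq\delta\}$. It has no fixed point,
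since $y'\neq x$. By Theorem~\ref{Cauty} the space $X$ is not rationally
acyclic, and hence neither is $P$.
\end{proof}

\subsection{Twin buildings and polygons}

\begin{thm}\label{Panels}
Let $\Delta$ be an admissible twin building of irreducible type and of rank at
least two. Then either all panels are totally disconnected, or every panel has
some finite dimension $n\geq1$ and is a Euclidean neighbourhood retract, a
homology $n$-manifold and homotopy equivalent to $S^n$.
\end{thm}

\begin{proof}
Suppose that the first alternative fails, and let $P$ be a panel. By
Proposition~\ref{Dichotomy} the space $K=P\setminus\{c\}$ is a dilation space
with $K^+=P$ for every $c\in P$. By Proposition~\ref{NotAcyclic} it satisfies
condition (iii) of Theorem~\ref{MainDilation}. The assertion follows from that
theorem, because the punctured panels cover $P$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MainPolygon}]
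Compact totally disconnected Hausdorff spaces have dimension zero. So by
Example~\ref{Examples}(b) and Theorem~\ref{Panels}, point rows and line
pencils are finite-dimensional. The point space is compact and is locally a
finite product of punctured point rows and line pencils
\cite[Chapters~1 and~2]{Polygons}. Hence it is finite-dimensional.

If the point space is connected, then its dimension is positive. For a compact
$m$-gon of finite positive dimension one has $m\in\{3,4,6\}$ by \cite{Knarr}
and \cite[Chapter~3]{Polygons}. For $m=3$ such a dimension is $2$, $4$, $8$ or
$16$ by \cite{Loewen}; see also \cite[54.11]{CPP}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MainTwin}]
The statement about panels follows from Example~\ref{Examples}(a) and
Theorem~\ref{Panels}. If $3\leq m_{rs}<\infty$, then the residues of type
$\{r,s\}$ are compact $m_{rs}$-gons \cite[Section~3.6]{HKM}. In case (ii)
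their panels are connected, and hence so are their point spaces.
Theorem~\ref{MainPolygon} gives $m_{rs}\in\{3,4,6\}$.
\end{proof}

\begin{rem}\label{WithoutCauty}
Sections~\ref{SecTwin}--\ref{SecDimension} are independent of
Theorem~\ref{Cauty}. On their own they show that a connected panel $P$ in
Theorem~\ref{Panels} is either as described there, or is acyclic and has
infinite cohomological dimension over $\Z$ and over every field. If $P$ is an
absolute neighbourhood retract, then so is the space $X$ in the proof of
Proposition~\ref{NotAcyclic}. In that case the classical Lefschetz theorem for
compact maps \cite{GD} already excludes the second possibility.
\end{rem}

\begin{thebibliography}{99}

\bibitem{AB} P.~Abramenko and K.~S. Brown, \textit{Buildings: Theory and
applications}, Grad. Texts in Math. 248, Springer, 2008.

\bibitem{Bredon} G.~E. Bredon, \textit{Sheaf theory}, 2nd ed., Grad. Texts in
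Math. 170, Springer, 1997.

\bibitem{Cauty05} R.~Cauty, R\'etractes absolus de voisinage alg\'ebriques,
\textit{Serdica Math. J.} 31 (2005), 309--354.

\bibitem{Cauty10} R.~Cauty, Points fixes des applications compactes dans les
espaces ULC, arXiv:1010.2401.

\bibitem{Cauty17} R.~Cauty, Un th\'eor\`eme de Lefschetz--Hopf pour les
fonctions \`a it\'er\'ees compactes, \textit{J. Reine Angew. Math.} 729
(2017), 1--27.

\bibitem{CMNN} D.~Clausen, A.~Mathew, N.~Naumann and J.~Noel, Descent in
algebraic $K$-theory and a conjecture of Ausoni--Rognes, \textit{J. Eur. Math.
Soc.} 22 (2020), 1149--1200.

\bibitem{Dranishnikov} A.~N. Dranishnikov, On a problem of P.~S. Aleksandrov,
\textit{Mat. Sb.} 135 (1988), 551--557.

\bibitem{Engelking} R.~Engelking, \textit{Theory of dimensions, finite and
infinite}, Heldermann, 1995.

\bibitem{Freudenthal} H.~Freudenthal, Kompakte projektive Ebenen,
\textit{Illinois J. Math.} 1 (1957), 9--13.

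\bibitem{GD} A.~Granas and J.~Dugundji, \textit{Fixed point theory}, Springer,
2003.

\bibitem{GKK} T.~Grundh\"ofer, N.~Knarr and L.~Kramer, Flag-homogeneous
compact connected polygons, \textit{Geom. Dedicata} 55 (1995), 95--114.

\bibitem{HKM} T.~Hartnick, R.~K\"ohl and A.~Mars, On topological twin
buildings and topological split Kac--Moody groups, \textit{Innov. Incidence
Geom.} 13 (2013), 1--71; arXiv:1201.3562.

\bibitem{Hatcher} A.~Hatcher, \textit{Algebraic topology}, Cambridge Univ.
Press, 2002.

\bibitem{Knarr} N.~Knarr, The nonexistence of certain topological polygons,
\textit{Forum Math.} 2 (1990), 603--612.

\bibitem{Polygons} L.~Kramer, \textit{Compact polygons}, Dissertation,
T\"ubingen, 1994; arXiv:math/0104064.

\bibitem{Loop} L.~Kramer, Loop groups and twin buildings, \textit{Geom.
Dedicata} 92 (2002), 145--178.

\bibitem{Loewen} R.~L\"owen, Topology and dimension of stable planes: On a
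conjecture of H.~Freudenthal, \textit{J. Reine Angew. Math.} 343 (1983),
108--122.

\bibitem{HTT} J.~Lurie, \textit{Higher topos theory}, Ann. of Math. Stud. 170,
Princeton Univ. Press, 2009.

\bibitem{MNN} A.~Mathew, N.~Naumann and J.~Noel, On a nilpotence conjecture of
J.~P. May, \textit{J. Topol.} 8 (2015), 917--932.

\bibitem{NS} T.~Nikolaus and P.~Scholze, On topological cyclic homology,
\textit{Acta Math.} 221 (2018), 203--409.

\bibitem{CPP} H.~Salzmann, D.~Betten, T.~Grundh\"ofer, H.~H\"ahl, R.~L\"owen
and M.~Stroppel, \textit{Compact projective planes}, de Gruyter, 1995.

\bibitem{Volpe} M.~Volpe, The six operations in topology, arXiv:2110.10212.

\end{thebibliography}

\end{document}
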